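\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
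\newcommand{\wh}{\widehat}
\DeclarePairedDelimiter{\braket}{\langle}{\rangle}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Edge universality for the non-backtracking matrix]{Edge Universality for the Non-Backtracking Matrix of Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 05C80, 15B52}
\keywords{Non-backtracking matrix, Ihara zeta function, Complex symmetric ensemble}

\begin{document}

\begin{abstract}
We study the non-backtracking matrix of the Erd\H{o}s--R\'enyi graph with any fixed average degree \(d>1\). We prove that its local eigenvalue statistics converge at every non-real point of the spectral edge, the circle whose radius is the square root of the Perron eigenvalue. The limit does not depend on \(d\) or on the point. It is not the Ginibre edge process, but the edge process of complex symmetric Gaussian matrices, whose existence we also establish. As a consequence, the Riemann hypothesis for the Ihara zeta function fails for almost every graph of average degree \(d\).
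\end{abstract}

\maketitle

\section{Introduction}

The universality conjecture for non-Hermitian matrices asserts that local eigenvalue statistics are determined by symmetry alone. For dense matrices with independent entries it is now a theorem. After the four moment theorem of Tao and Vu~\cite{TV15}, Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES} proved that the edge statistics are always those of the Ginibre ensemble. The spectral radius was treated in~\cite{CEX} and the bulk in~\cite{MO,DY}. Directed graphs and sparse matrices with at least \(n^{\epsilon}\) non-zero entries per row were covered in~\cite{He,Os}.

The non-Hermitian matrix that arises most naturally in the study of networks lies outside of this theory. It is the \emph{non-backtracking matrix} \(B\) of an undirected graph of bounded average degree \(d\). Its eigenvalues are the inverse poles of the Ihara zeta function~\cite{Bass,Terras}, and its outliers are the basis of spectral community detection~\cite{Krz}. For the Erd\H{o}s--R\'enyi graph, Bordenave, Lelarge and Massouli\'e~\cite{BLM} proved that the Perron eigenvalue is \(\lambda_1=d+o(1)\) and that all other eigenvalues have modulus at most \(\sqrt d+o(1)\). A corresponding lower bound of Alon--Boppana type was obtained only very recently~\cite{McK}. For directed graphs of bounded degree see~\cite{CZ,BZ} on the location of the edge and~\cite{HH} on the global density. All these results concern the macroscopic scale, as does the cavity computation of the density of \(B\) in~\cite{SKZ}. Terras~\cite{Terras} compared the spacings of the poles for irregular graphs numerically with those of the Ginibre ensemble, but we are not aware of a rigorous result on individual non-real eigenvalues at the edge. Regular graphs are a different matter. Their non-backtracking spectrum is a function of the Hermitian adjacency spectrum, for which edge universality was proved by Huang, McKenzie and Yau~\cite{HMY}.

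In this paper we determine the local statistics of \(B\) near the circle \(\abs z=\sqrt{\lambda_1}\), away from the real axis, for every fixed \(d>1\). They are universal, but they are not of Ginibre type. Reversing a non-backtracking walk gives another one, and this symmetry survives in the scaling limit. The limit is the edge process of \emph{complex symmetric} Gaussian matrices, the class \(\mathrm{AI}^\dagger\) in the classification of~\cite{HKKU}. In particular, with high probability many eigenvalues lie outside of the circle. Thus almost every graph violates the graph-theoretic Riemann hypothesis, whereas a positive proportion of regular graphs satisfies it by~\cite{HMY}.

The method of~\cite{CES} rests on Girko's formula, an optimal local law for the Hermitization, and a lower bound on the smallest singular value. There are two obstacles to following it. First, at bounded degree the resolvent entries do not concentrate, and these inputs are not available. Second, there is no Gaussian matrix whose moments match those of \(B\). Even the density at the edge depends on the local geometry of the graph. For regular graphs it degenerates, since all non-real eigenvalues lie on the circle.

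Our proof uses neither Girko's formula nor a singular value bound for the graph. It has three ingredients. The first is a local law \emph{outside} of the spectrum, down to the distance \(n^{-1/2+\epsilon}\). We fix the spectral parameter and add the edges one by one, so that the spectrum grows towards it, and we stop when \(n^{1/2+\epsilon}\) edges are still missing. The second is the replacement of the missing edges by a Gaussian matrix. The bounds needed for this step are made part of the test function, and a one-sided inequality shows that they have to be checked only in the Gaussian model. The third is a comparison theorem for Gaussian perturbations of a general matrix-valued holomorphic function. It shows that the zeros of the determinant depend on this function only through traces of words of length at most four.

Several ideas are adapted from earlier work. Martingale proofs of local laws along a Gaussian flow go back to~\cite{vSW}, and a Bernoulli flow for Erd\H{o}s--R\'enyi graphs was recently introduced in~\cite{HK}. Including the good event in the test function is a device from~\cite{TV11}. The second moment of the characteristic polynomial and the one-point function of the complex symmetric Gaussian ensemble were computed in~\cite{AAKP} and~\cite{AFS}. We rederive them in the form we need, by a Kac--Rice argument in the spirit of~\cite{Fyo}.

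\subsection*{Notations and conventions}
We write \(\norm{A}\) for the operator norm, \(\norm{A}_2\) for the Hilbert--Schmidt norm, \(\overline A\) for the entrywise conjugate, \(\abs A=(A^*A)^{1/2}\), and \(\braket A=n^{-1}\Tr A\) for an \(n\times n\) matrix. For vectors, \(\norm x\) is the Euclidean and \(\norm x_p\) the \(\ell^p\) norm. The standard basis is \(e_1,\dots,e_n\), and \(\be=n^{-1/2}(1,\dots,1)^T\). The symbol \(\Av\) denotes the average over \((a,b)\in[n]^2\), and \(\Av_b\) the average over \(b\) alone. A GOE matrix \(W\) is normalized by \(\E W_{ab}^2=1+\delta_{ab}\).

Constants \(c,C>0\), and those implicit in \(\lesssim\), \(\sim\) and \(\cO\), may depend on all fixed parameters. An event has \emph{very high probability} if its complement has probability \(\cO(n^{-D})\) for all \(D\). We write \(f\prec g\) or \(f=\cO_\prec(g)\) if for every \(\xi>0\) we have \(\abs f\le n^\xi g\) with very high probability. Finally, \(\chi\colon[0,\infty)\to[0,1]\) is a smooth function that equals \(1\) on \([0,1]\) and \(0\) on \([2,\infty)\).

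\section{Model and main results}

Fix \(d>1\) and let \(\cG(n,d/n)\) be the graph on \([n]\) in which each edge is present independently with probability \(d/n\). Its non-backtracking matrix \(B\) is indexed by the oriented edges. We have \(B_{ef}=1\) if \(f\) starts at the endpoint of \(e\) and is not the reversal of \(e\), and \(B_{ef}=0\) otherwise. We denote the eigenvalues of \(B\) by \(\lambda_i\), where \(\lambda_1\ge\abs{\lambda_2}\ge\dots\). For \(\theta\in(0,\pi)\) we define the point process
\begin{equation}\label{eq:Pi}
\Pi_n^\theta:=\sum_i\delta_{w_i},\qquad \lambda_i=\sqrt{\lambda_1}\,e^{\ii\theta}\Bigl(1+\frac{w_i}{\sqrt{n(d-1)}}\Bigr).
\end{equation}

The reference ensemble is the \(N\times N\) matrix \(X=X^T\) whose entries \(X_{ab}\), \(a\le b\), are independent rotation invariant complex Gaussians with \(\E\abs{X_{ab}}^2=(1+\delta_{ab})/N\). We denote its eigenvalues by \(\sigma_1,\dots,\sigma_N\). Convergence of point processes means convergence in distribution for the vague topology.

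\begin{theorem}[The complex symmetric edge process]\label{thm:gauss}
As \(N\to\infty\), the point process \(\sum_i\delta_{\sqrt N(\sigma_i-1)}\) converges to a point process \(\Pi\) on \(\CC\). Its intensity at \(w\), with \(x=\Re w\), is
\begin{equation}\label{eq:rho}
\rho(x)=\frac{1}{4\pi\sqrt{2\pi}}\int_0^\infty\!\!\int_0^\infty yy'(y+y')\exp\Bigl(-\frac{(y'+2x)^2}{2}+xy-\frac{y^2}{4}\Bigr)\dd y\dd y'.
\end{equation}
\end{theorem}

\begin{remark}
By Laplace's method, \(\rho(x)\to1/\pi\) as \(x\to-\infty\) and \(e^{x^2}\rho(x)\to 1/(2\sqrt2\pi)\) as \(x\to+\infty\). The Ginibre edge density has the same limit at \(-\infty\), but it decays like \(e^{-(2+o(1))x^2}\). Hence \(\Pi\) is not a shifted or rescaled Ginibre edge process.
\end{remark}

Our main result is that \(\Pi\) describes the edge of the non-backtracking spectrum.

\begin{theorem}[Edge universality]\label{thm:main}
Fix \(d>1\) and distinct angles \(\theta_1,\dots,\theta_q\in(0,\pi)\). As \(n\to\infty\), the point processes \(\Pi_n^{\theta_1},\dots,\Pi_n^{\theta_q}\) converge jointly to \(q\) independent copies of \(\Pi\).
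\end{theorem}

The Ihara zeta function of the graph is \(\det(1-uB)^{-1}\). It is said to satisfy the \emph{Riemann hypothesis} if it has no poles with \(\lambda_1^{-1}<\abs u<\lambda_1^{-1/2}\), see~\cite{Terras}.

\begin{corollary}\label{cor:RH}
For every \(d>1\), the probability that \(\cG(n,d/n)\) satisfies the Riemann hypothesis tends to zero. The number of poles that violate it, and also \(\sqrt n\,(\abs{\lambda_2}-\sqrt{\lambda_1})\), tend to \(+\infty\) in probability.
\end{corollary}

\begin{proof}
Fix \(x>0\). Since \(\rho>0\), the process \(\Pi\) has a point in the disc \(\abs{w-x-1}<1\) with positive probability. Apply Theorem~\ref{thm:main} and let \(q\to\infty\).
\end{proof}

\begin{remark}
The radius in~\eqref{eq:Pi} is random. This is natural, since already the number of edges has relative fluctuations of order \(n^{-1/2}\). Theorem~\ref{thm:main} asserts convergence in distribution. We do not prove convergence of the correlation functions of \(B\), and we do not treat the two real points of the circle.
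\end{remark}

\subsection{Proof strategy}\label{sec:strategy}
Let independent uniform pairs \((a,b)\in[n]^2\) arrive at the times of a Poisson process of rate \(n/2\). Let \(\cG_s\) be the multigraph formed by the pairs that arrived up to time \(s\), and let \(\cF_s\) be the associated filtration. At time \(s=d/(1-d/n)\), and conditioned on being simple, \(\cG_s\) has the law of \(\cG(n,d/n)\). From now on we write \(d\) for this time, which does not affect the limit of~\eqref{eq:Pi}. Until the last step \(B\) and \(\lambda_1\) refer to \(\cG_d\). Define the complex symmetric \(n\times n\) matrix
\[
H_s(u):=1+\sum_{(a,b)\in\cG_s}\frac{u^2(e_ae_a^T+e_be_b^T)-u(e_ae_b^T+e_be_a^T)}{1-u^2},\qquad G=G_s(u):=H_s(u)^{-1}.
\]
The Ihara--Bass formula~\cite{Bass} states that \(\det(1-uB)=(1-u^2)^{\#\text{edges}}\det H_d(u)\). As a power series, \(G_{ij}\) is the sum of \(u^{\text{length}}\) over the non-backtracking walks from \(i\) to \(j\).

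Put \(x_a:=Ge_a\) and \(\gamma_a:=G_{aa}-1\). We write \(\delta f\) for the increment of a quantity \(f\) when the edge \((a,b)\) is added. Let \(g\) be the \(2\times2\) matrix of the entries of \(G\) with indices \(a,b\), and let \(\sigma=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)\). By the Woodbury identity,
\begin{equation}\label{eq:update}
\begin{gathered}
\delta G=(x_a,x_b)\,\cT\,(x_a,x_b)^T,\qquad \fd:=(1-uG_{ab})^2-u^2\gamma_a\gamma_b,\\
\cT:=\Bigl(\frac\sigma u+1-g\Bigr)^{-1}=\frac{u}{\fd}\begin{pmatrix}u\gamma_b&1-uG_{ab}\\1-uG_{ab}&u\gamma_a\end{pmatrix},
\end{gathered}
\end{equation}
and \(\det H\) is multiplied by \(\fd/(1-u^2)\). If \(G_{ab}\), \(\gamma_a\gamma_b\) and \(1/\fd\) are bounded, then
\begin{equation}\label{eq:Texp}
\begin{split}
\cT_{12}&=u+u^2G_{ab}+\cO\bigl(\abs{G_{ab}}^2+\abs{\gamma_a}\abs{\gamma_b}\bigr),\\
\cT_{11}&=u^2\gamma_b\bigl(1+\cO(\abs{G_{ab}}+\abs{\gamma_a}\abs{\gamma_b})\bigr),
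\end{split}
\end{equation}
and similarly for \(\cT_{22}\).

We encode zeros by their power sums. Fix \(r>0\) and an integer \(k_0\). Let \(\cD\) be the disjoint union of \(q\) copies of the disc \(\abs w\le r+1\), and let \(\Gamma\subset\cD\) be the union of the circles \(\abs w=r\). For a holomorphic function \(f\) on \(\cD\), let \(\fp[f]\) be the vector of the sums \(\sum w^k\), \(0\le k\le k_0\), over the zeros of \(f\) inside each of the \(q\) circles. If \(f\) is multiplied on \(\Gamma\) by \(e^{v}\), these sums change by
\begin{equation}\label{eq:dp}
-\frac{k}{2\pi\ii}\oint w^{k-1}v(w)\dd w .
\end{equation}
Let \(\varphi\) be a smooth function with values in \([0,1]\) and bounded derivatives. Set \(a_N:=\E\varphi(\fp[f])\), where on the \(j\)-th disc \(f(w)=\det(X^{(j)}-e^{w/\sqrt N})\), with independent copies \(X^{(j)}\) of \(X\).

Fix a sufficiently small \(\epsilon>0\). We compare the graph with the Gaussian ensemble of any dimension \(N\in[n^\epsilon,n^{3\epsilon}]\), and we set
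\begin{equation}\label{eq:par}
K:=\sqrt N,\quad \eta:=K^{-1/10},\quad \Lambda:=n^{\epsilon/1000},\quad t:=\frac{dK}{\sqrt{n(d-1)}},\quad s_*:=d-t .
\end{equation}
The following definition collects the properties of \(G_{s_*}\) that determine the limit.

\begin{definition}\label{def:adm}
Let \(Q(w)\) be a complex symmetric matrix of size at most \(n\), and let \(\fc(w)\) be a scalar with \(\abs{\fc}\le n\), both holomorphic on \(\cD\). The matrices \(Q(w)\) and \(\overline{Q(w)}\) are called \emph{letters}. Two letters are \emph{paired} if they are \(Q(w)\) and \(\overline{Q(w')}\) with \(w,w'\) in the same disc. We call \((Q,\fc)\) \emph{admissible} if, uniformly on \(\cD\) and for all letters \(Q_i\),
\[
\abs{\Tr Q-\fc}+\norm Q\lesssim\eta K^{-1/2},\qquad \abs{\Tr Q_1\cdots Q_k-\mu_k}\lesssim\eta K^{-k/2},\quad k=2,3,4 .
\]
Here \(\mu_2=e^{-(w+\overline{w'})/K}\) for paired letters, \(\mu_4=K^{-2}\) if all cyclically adjacent letters are paired, and \(\mu_k=0\) in all other cases.
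\end{definition}

In Section~\ref{sec:law} we construct a real \(\cF_{s_*}\)-measurable random variable \(\Delta\) that does not depend on \(N\). On the \(j\)-th disc of \(\cD\) we use the spectral parameter
\begin{equation}\label{eq:u}
u=u(w):=(d+\Delta)^{-1/2}\exp\Bigl(-\ii\theta_j-\frac{w}{\sqrt{n(d-1)}}\Bigr).
\end{equation}

\begin{proposition}[Local law outside of the spectrum]\label{prop:law}
There is an event \(\mathcal E\in\cF_{s_*}\) of probability \(1-\cO(n^{-c})\) on which \(\abs\Delta\le(\Lambda/n)^{1/2}\), the matrix \(G=G_{s_*}(u(w))\) is holomorphic on \(\cD\), and the pair
\begin{equation}\label{eq:Q}
Q:=u\sqrt{t/n}\,G,\qquad \fc:=u\sqrt{tn}
\end{equation}
is admissible. Moreover, on \(\mathcal E\) we have \(\norm{Gv}^2\lesssim\Lambda/t\) for \(v\in\{e_1,\dots,e_n,\be\}\), and
\begin{equation}\label{eq:deloc}
\sum_{ij}\sup_\cD\abs{G_{ij}}^4+n\sum_i\sup_\cD\abs{(G\be)_i}^4+\Bigl(\sum_i\sup_\cD\abs{\gamma_i}^2\Bigr)^2\lesssim nK .
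\end{equation}
\end{proposition}

\begin{proposition}[Gaussian comparison]\label{prop:gauss}
Let \((Q,\fc)\) be admissible and let \(W\) be a GOE matrix. Then
\[
\E\varphi\bigl(\fp[\det(1-Q(W-\fc))]\bigr)=a_N+\cO(n^{-c}).
\]
Moreover, fix a set of at most \(n^3\) holomorphic vector-valued functions \(y\) on \(\cD\) with \(\norm y\le1\). With probability \(1-\cO(n^{-c})\), the matrix \(T:=(W-\fc)(1-Q(W-\fc))^{-1}\) exists and satisfies \(\abs{y^TTy}\le K^2\) for all these \(y\) and all \(w\) with \(\dist(w,\Gamma)\le1/K\).
\end{proposition}

\begin{proposition}[Location of the edge]\label{prop:perron}
With probability \(1-\cO(n^{-c})\) we have \(\lambda_1=d+\Delta+\cO(n^{-1/2}K^{-1/5})\).
\end{proposition}

Section~\ref{sec:ref} contains the estimates on the reference ensemble. In Section~\ref{sec:univ} we prove Proposition~\ref{prop:gauss}, replace the last edges by a GOE matrix, and deduce both theorems. Proposition~\ref{prop:law} is proved in Section~\ref{sec:law} and Proposition~\ref{prop:perron} in Appendix~\ref{app:perron}.

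\section{Estimates for the complex symmetric Gaussian ensemble}\label{sec:ref}

The law of \(X\) is invariant under \(X\mapsto U^TXU\) for unitary \(U\). By Takagi's factorization, such a map brings any complex symmetric matrix to the diagonal matrix of its singular values. Taking \(U\) diagonal shows that distinct principal minors of \(X\) are orthogonal. A principal minor of size \(j\) has second moment \(N^{-j}\sum_{\pi\in S_j}2^{\#\text{cycles}(\pi)}=N^{-j}(j+1)!\). Hence for the \(k\times k\) corner \(X_k\) of \(X\),
\begin{equation}\label{eq:second}
\E\abs{\det(X_k+\diag(z_1,\dots,z_k))}^2=\int_0^\infty xe^{-x}\prod_{i=1}^k\Bigl(\abs{z_i}^2+\frac xN\Bigr)\dd x .
\end{equation}

\begin{lemma}\label{lem:density}
The intensity of \(\sum_i\delta_{\sqrt N(\sigma_i-1)}\) converges to~\eqref{eq:rho} locally uniformly. The number \(\nu\) of its points in a fixed disc \(\abs w\le r\) satisfies \(\E4^{\nu}\lesssim1\).
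\end{lemma}

\begin{proof}
Let \(P_i(z'):=\det(X-z')/(\sigma_i-z')\). We apply the Kac--Rice formula to the solutions \((z,[v])\in\CC\times\mathbf{CP}^{N-1}\) of \((X-z)v=0\). For a unit vector \(v\) let \(y:=\abs{v^Tv}^2\). Up to a phase, \(v=f_1\cos\phi+\ii f_2\sin\phi\) with real orthonormal \(f_1,f_2\) and \(\cos2\phi=\sqrt y\). Complete \(v\) to a unitary matrix \(U\) by the column \(f_1\sin\phi-\ii f_2\cos\phi\) and by real columns. Then
\[
U^TU=\begin{pmatrix}\sqrt y&\sqrt{1-y}\\\sqrt{1-y}&-\sqrt y\end{pmatrix}\oplus 1_{N-2}.
\]
Put \(a=N\abs z^2\) and \(a'=N\abs{z'}^2\). The equation prescribes the first column of \(U^TXU\), and the density of this column at the prescribed value is \(\frac12(N/\pi)^Ne^{-a+ay/2}\). Given this column, the Schur complement formula shows that \(\det(X-z')/(z-z')\) is distributed, up to a phase, as
\[
\sqrt y\,\det\Bigl(X_{N-1}+\diag\Bigl(\frac{z'-z+zy}{\sqrt y},-z',\dots,-z'\Bigr)\Bigr).
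\]
The Jacobian of the equation is the squared modulus of this expression at \(z'=z\). The projective space has volume \(\pi^{N-1}/(N-1)!\), and for uniform \(v\) the variable \(y\) has density \(\frac{N-1}2(1-y)^{(N-3)/2}\). With~\eqref{eq:second} we obtain
\[
\E\sum_if(\sigma_i)\abs*{\frac{P_i(z')}{P_i(\sigma_i)}}^2=\int_\CC f(z)\rho_N(z,z')\dd^2z
\]
for \(f\ge0\), where
\[
\begin{split}
\rho_N(z,z')=\frac{N}{4\pi(N-2)!}&\int_0^1(1-y)^{\frac{N-3}2}e^{-a+ay/2}\\
&\times\int_0^\infty xe^{-x}(x+a')^{N-2}\bigl(xy+N\abs{z'-z+zy}^2\bigr)\dd x\dd y .
\end{split}
\]
For \(z,z'=1+\cO(N^{-1/2})\) we have \((1-y)^{(N-3)/2}e^{ay/2}\lesssim e^{-\sqrt Ny}\) and
\[
\frac{(x+a')^{N-2}e^{-x-a'}}{(N-2)!}\lesssim N^{-1/2}e^{-x/\sqrt N}.
\]
In the variables \(x/\sqrt N\) and \(\sqrt Ny\), Stirling's formula and dominated convergence show that \(\rho_N(z,z)/N\) converges to~\eqref{eq:rho}. The same bounds give \(\rho_N(z,z')\lesssim Ne^{a'-a}\sim N\abs{z'/z}^{2N}\).

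Let \(f_i(w):=(\sigma_i/z')^NP_i(z')/P_i(\sigma_i)\) with \(z'=1+w/\sqrt N\), and let \(w_i=\sqrt N(\sigma_i-1)\). The last bound and the mean value inequality give
\[
\E\sum_{\abs{w_i}\le r}\ \sup_{\abs{w-w_i}\le4r}\abs{f_i(w)}^2\lesssim1 .
\]
We have \(f_i(w_i)=1\), and \(f_i\) has at least \(\nu-1\) zeros within distance \(2r\) of \(w_i\). By Jensen's formula each supremum is at least \(4^{\nu-1}\).
\end{proof}

The next lemma plays the role of the Ginibre estimate from~\cite{CESlsv} in~\cite{CES}. That estimate was proved by supersymmetry. Here subharmonicity is sufficient.

\begin{lemma}\label{lem:wegner}
Let \(\abs z=1+\cO(N^{-1/2})\). For every \(x>0\), the number \(k\) of singular values of \(X-z\) in \([0,x]\) satisfies
\begin{equation}\label{eq:wegner}
\E k\lesssim N^{3/2}x^2\log N .
\end{equation}
For every \(\xi>0\), with probability \(1-\cO(N^{-\xi})\) we have \(\norm{(X-e^{w/\sqrt N})^{-1}}_2\lesssim N^{3/4+4\xi}\) for all \(w\) with \(\abs{\abs w-r}\le N^{-\xi}\).
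\end{lemma}

\begin{proof}
By rotation invariance, \(\E\log\abs{\det(1-X/z)}=\E\sum_i\log_+\abs{\sigma_i/z}\). This is a non-negative convex function of \(\log\abs z\). By~\eqref{eq:second} and Jensen's inequality it is \(\cO(\log N)\) for \(\abs z\ge1-CN^{-1/2}\), for any \(C\). Its slope in such a range is therefore \(\cO(\sqrt N\log N)\). Let \(X'\) be an independent copy of \(X\) and let \(\tau\le N^{-1/2}\). Since \(X+\sqrt\tau X'\) has the law of \(\sqrt{1+\tau}X\), the quantity
\[
I:=\E\bigl[\log\abs{\det(X-z+\sqrt\tau X')}\bigm|X\bigr]-\log\abs{\det(X-z)}
\]
satisfies \(\E I\lesssim\tau\sqrt N\log N\).

To bound \(I\) from below, bring \(X-z\) to its Takagi form \(\Sigma\), with increasing entries. By subharmonicity, setting independent entries of \(X'\) to zero can only decrease \(I\). Thus \(I\ge0\). Keeping only the \(k\times k\) corner we get
\[
I\ge\E'\log\abs{\det(\Sigma_k+\sqrt\tau X_k')}-k\log x\ge\E'\log\abs{\det\sqrt\tau X_k'}-k\log x\ge\frac k2\log\frac{ck\tau}{Nx^2},
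\]
where \(\E'\) integrates over \(X'\). In the second step we multiplied \(\Sigma_k\) by a uniform phase and used subharmonicity again. In the third step we kept only an off-diagonal block of size \(\lfloor k/2\rfloor\), its transpose, and one diagonal entry if \(k\) is odd. We also used that for a standard complex Ginibre matrix of size \(j\), \(\abs{\det}^2\) is a product of Gamma variables with parameters \(1,\dots,j\).

Hence \(I\ge k\) whenever \(k\ge CNx^2/\tau\). The choice \(\tau=\min\{CNx^2,N^{-1/2}\}\) gives~\eqref{eq:wegner}.

By~\eqref{eq:wegner}, the sum of the inverses of the singular values below \(N^{-3/4}\) has expectation \(\cO(N^{3/4}\log N)\). The sum of the inverse squares of the other ones has expectation \(\cO(N^{3/2}\log^2N)\). So \(\E\norm{(X-z)^{-1}}_2\lesssim N^{3/4}\log N\). By Lemma~\ref{lem:density}, with probability \(1-\cO(N^{-\xi})\) the resolvent has no pole with \(\abs{\abs w-r}\le2N^{-\xi}\). The last claim now follows from the mean value property on discs of radius \(N^{-\xi}\) and Markov's inequality for the integral of the norm over \(\abs w\le r+1\).
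\end{proof}

\section{Edge universality for the non-backtracking matrix}\label{sec:univ}

Both theorems follow from Proposition~\ref{prop:perron} and the next statement.

\begin{proposition}\label{prop:main}
For \(N\in[n^\epsilon,n^{3\epsilon}]\) we have, on the event \(\mathcal E\),
\[
\E\bigl[\varphi\bigl(\fp[\det H_d(u(\cdot))]\bigr)\bigm|\cF_{s_*}\bigr]=a_N+\cO(n^{-c}).
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:gauss} and~\ref{thm:main}]
The random variable \(\varphi(\fp[\det H_d])\) does not depend on \(N\). Given \(N\le N'\le N^2\), choose \(n\) with \(n^\epsilon\le N\) and \(N^2\le n^{3\epsilon}\). Proposition~\ref{prop:main} gives \(\abs{a_N-a_{N'}}\lesssim N^{-c}\). These errors are summable under repeated squaring, so \(a_N\) converges.

By Lemma~\ref{lem:density} the Gaussian point processes are tight. Every subsequential limit has intensity~\eqref{eq:rho}, and so it has no point on \(\Gamma\). The power sums determine a finite configuration, and by Newton's identities they do so continuously. Since \(r\), \(k_0\) and \(\varphi\) are arbitrary, the limit is unique. This proves Theorem~\ref{thm:gauss}.

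The graph \(\cG_d\) is simple with probability bounded from below. The probability that \(\cG_{s_*}\) is simple and \(\cG_d\) is not is \(\cO(t)\). Hence Proposition~\ref{prop:main} shows that the expectation of \(\varphi(\fp[\det H_d])\), given that \(\cG_d\) is simple, converges to \(\lim a_N\). So under this conditioning the zeros of \(\det H_d(u(\cdot))\) at the \(q\) angles converge to independent copies of \(\Pi\). By the Ihara--Bass formula these zeros correspond to the eigenvalues \(1/u(w)\) of \(B\). By Proposition~\ref{prop:perron}, the coordinates in~\eqref{eq:u} and~\eqref{eq:Pi} differ by \(o(1)\) in probability, locally uniformly. This proves Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gauss}}
We realize \(W\) as a quadratic function of a much larger Gaussian matrix. In this representation \(Q\) enters only through the traces of its words.

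\subsubsection*{Reformulation}
Let \(\cW\) be the set of triples \(\zeta=(w,\lambda,y)\) with \(\dist(w,\Gamma)\le1/K\), \(\lambda\in\CC\), \(\abs\lambda\le K^{-2}\), and \(y\) in the given set, which we may assume to be non-empty. We equip \(\cW\) with the uniform probability measure. Put \(Q(\zeta):=Q(w)+\lambda y(w)y(w)^T\). These matrices still satisfy the bounds of Definition~\ref{def:adm}.

Let \(L:=2n^{100}\), let \(\Sigma\) be the direct sum of \(L/2\) copies of \(\sigma\), and let \(\Xi\) be a matrix with \(L\) columns and independent standard real Gaussian entries. Define the \(L\times L\) matrices
\[
Y(\zeta):=L^{-1/2}\bigl(\Xi^TQ(\zeta)\Xi-\fc(w)\bigr),\qquad \wh R:=(\Sigma-Y)^{-1},\qquad \Sigma_\fc:=\Sigma+L^{-1/2}\fc .
\]
With \(W_L:=L^{-1/2}\Xi\Sigma_\fc^{-1}\Xi^T\) and \(R_L:=(1-QW_L)^{-1}Q\) we have
\begin{equation}\label{eq:dual}
\det(\Sigma-Y)=\det\Sigma_\fc\,\det(1-QW_L),\qquad \wh R=\Sigma_\fc^{-1}+L^{-1/2}\Sigma_\fc^{-1}\Xi^TR_L\Xi\Sigma_\fc^{-1}.
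\end{equation}
Let \(\Xi_1,\Xi_2\) consist of the odd and even columns of \(\Xi\). Then \(\Xi\Sigma\Xi^T=\Xi_1\Xi_2^T+\Xi_2\Xi_1^T\), and \((\Xi_1\Xi_1^T)^{-1/2}\Xi_1\Xi_2^T\) is a square matrix with independent standard Gaussian entries. We take for \(W\) the sum of this matrix and its transpose, divided by \(\sqrt2\). Since \(\Sigma_\fc^{-1}=(\Sigma-L^{-1/2}\fc)/(1-\fc^2/L)\), with very high probability
\begin{equation}\label{eq:couple}
\norm{L^{-1}\Xi\Xi^T-1}+\sup_w\norm{W_L-(W-\fc)}\le n^{-40}.
\end{equation}
In particular \(\norm{\wh R-\Sigma_\fc^{-1}}_2\sim\sqrt L\norm{R_L}_2\).

For a large integer \(p\) we define the observable
\[
F:=\varphi\bigl(\fp[\det(\Sigma-Y)]\bigr)\,\chi\biggl(\int_\cW\Bigl(\frac{\cN(\zeta)}{LK^{1+1/200}}\Bigr)^p\dd\zeta\biggr),\qquad \cN:=\norm{\wh R}_2^2+\abs{\Tr\wh R}^2,
\]
where \(\fp\) is evaluated at \(\lambda=0\). The function \(Y\) is Lipschitz in \((w,\lambda)\) with constant \((n+\norm\Xi)^C\). By the resolvent identity, \(\cN\) is comparable to its maximum \(\cN_*\) on a set of measure at least \((n+\norm\Xi)^{-C}\cN_*^{-2}\). So on the support of \(F\),
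\begin{equation}\label{eq:supN}
\cN_*\lesssim LK^{1+1/200}(n+\norm\Xi)^{C/p}.
\end{equation}
In particular \(F\), extended by zero where some \(\wh R(\zeta)\) does not exist, is a smooth function of \(\Xi\).

\subsubsection*{Derivatives of the observable}
We add a conjugate copy of \(\cW\), on which \(Q\), \(\fc\) and \(Y\) take the conjugate values, and we use Wirtinger derivatives. Let \(\partial^\zeta\) be the symmetric \(L\times L\) matrix of derivatives defined by \(\mathrm dF=\sum_\zeta\Tr(\mathrm dY(\zeta)\partial^\zeta)F\). A derivative of order \(k\) is a measure in \(\zeta_1,\dots,\zeta_k\), and \(\sum_\zeta\) denotes integration against it. We claim that
\begin{equation}\label{eq:derF}
\sum_{\zeta_1,\dots,\zeta_k}\abs[\big]{\Tr(\partial^{\zeta_1}\cdots\partial^{\zeta_k})F}\lesssim\cN_*^{k/2}.
\end{equation}
Indeed, by~\eqref{eq:dp} a derivative of \(\fp\) produces one factor \(\wh R\), and a derivative of \(\wh R\) replaces it by two such factors. Every index of every derivative is thus attached to a factor \(\wh R\) or its conjugate. After contracting the indices we obtain a product of traces of non-empty words in these factors. Such a trace is bounded by the product of the numbers \(\cN(\zeta)^{1/2}\) over its factors. For words of length one this holds by definition, and for longer words by the Cauchy--Schwarz inequality. So each derivative costs a factor \(\cO(\cN_*^{1/2})\). The integrals of \(\cN^p\) that come from differentiating the cutoff are bounded on its support. This proves~\eqref{eq:derF}. The same bound holds for each entry of the matrix \(\partial^{\zeta_1}\cdots\partial^{\zeta_k}F\). By~\eqref{eq:supN}, for large \(p\) the expectation of the left side of~\eqref{eq:derF} is \(\cO((LK^{1+1/100})^{k/2})\).

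\subsubsection*{Interpolation}
Let \((Q,\fc)\) depend absolutely continuously on a parameter \(x\), and denote the derivative by a dot. Then
\[
\frac{\mathrm d}{\mathrm dx}\E F=L^{-1/2}\E\sum_\zeta\Tr\bigl[(\Xi^T\dot Q(\zeta)\Xi-\dot\fc(\zeta))\partial^\zeta\bigr]F .
\]
For a deterministic matrix \(A\) and a product \(P\) of matrices \(\partial^{\zeta_i}\), Gaussian integration by parts in the first factor \(\Xi\) gives
\[
\E\Tr(\Xi^TA\Xi P)F=\Tr A\;\E\Tr(P)F+2L^{-1/2}\E\sum_\zeta\Tr\bigl(\Xi^TQ(\zeta)A\Xi P\partial^\zeta\bigr)F .
\]
We iterate this identity \(k_1\) times and use the cyclicity of the trace. The result is
\begin{equation}\label{eq:interp}
\begin{split}
\frac{\mathrm d}{\mathrm dx}\E F=\sum_{k=1}^{k_1}\frac{2^{k-1}}{kL^{k/2}}\E\sum_{\zeta_1,\dots,\zeta_k}&\frac{\mathrm d}{\mathrm dx}\Bigl[\Tr Q(\zeta_k)\cdots Q(\zeta_1)-\fc(\zeta_1)\mathbf 1_{k=1}\Bigr]\\
&\times\Tr(\partial^{\zeta_1}\cdots\partial^{\zeta_k})F+\mathcal R .
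\end{split}
\end{equation}
Suppose that the path has the following three properties. We have \(\norm Q\lesssim\eta K^{-1/2}\). We have \(\int\sup_\zeta\norm{\dot Q}\dd x\lesssim1\). The supremum over \(\zeta_1,\dots,\zeta_k\) of the modulus of the derivative of the square bracket has integral
\begin{equation}\label{eq:TV}
\cO\bigl(\eta^{\max\{1,k-4\}}K^{-k/2}\bigr).
\end{equation}
Then the \(k\)-th term of~\eqref{eq:interp} contributes \(\cO(\eta^{\max\{1,k-4\}}K^{k/200})\) to the change of \(\E F\). The remainder contributes \(\cO(n^C(\eta K^{1/200})^{k_1})\), with \(C\) independent of \(k_1\). For large \(k_1\), the total change of \(\E F\) is therefore \(\cO(\eta^{1/2})\).

We now construct such a path. For an integer \(M\), let \(V_1,\dots,V_q\) be \(2qM\times M\) matrices whose columns are the \(qM\) distinct vectors \((e_{2i-1}+\ii e_{2i})/\sqrt2\). Put
\[
J_M(w):=e^{-w/K}M^{-1/2}V_jV_j^T\quad\text{on the \(j\)-th disc.}
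\]
We have \(\Tr J_M=0\), and the product of two letters of \(J_M\) that are not paired is zero. A word of length \(2k\) whose adjacent letters are all paired has trace \(M^{1-k}\) times the product of the exponential factors. In particular \((J_N,0)\) is admissible.

Let \(M_1=\lceil K^{1/2}\rceil\) and \(M_2=\lceil K^3\rceil\). For \(0\le x\le1\) consider
\[
\sqrt{1-x}\,Q\oplus\alpha J_{M_1}\oplus\beta J_{M_2},\qquad \alpha^4=\frac{M_1}{K^2}\bigl(1-(1-x)^2\bigr),\qquad\alpha^2+\beta^2=x+\frac{M_1}{K^2},
\]
with the scalar \(\sqrt{1-x}\,\fc\). The number \(\beta>0\) exists because \(\alpha^2\le x+M_1/(2K^2)\). We precede this path by a segment on which \(x=\alpha=0\) and \(\beta^2\) grows from \(0\) to \(M_1/K^2\).

The choice of \(\alpha\) and \(\beta\) keeps the main terms of the traces of length two and four constant, up to a variation of \(\cO(K^{-3/2})\) and \(\cO(K^{-3})\), respectively. The error terms in Definition~\ref{def:adm} are multiplied by monotone functions of \(x\). This gives~\eqref{eq:TV} for \(k\le4\). Each of the three blocks has norm \(\cO(\eta K^{-1/2})\), and the fourth powers of its singular values sum to \(\cO(K^{-2})\). The coefficients of the blocks have boundedly many intervals of monotonicity, so~\eqref{eq:TV} also holds for \(k\ge5\).

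The endpoint of the path does not depend on \(Q\). We use the path once for \((Q,\fc)\), and once for \((J_N,0)\) with all \(y\) replaced by zero. This gives
\begin{equation}\label{eq:compare}
\E F(Q,\fc)=\E F(J_N,0)+\cO(\eta^{1/2}).
\end{equation}

\subsubsection*{Conclusion}
The matrices \(X^{(j)}:=N^{-1/2}V_j^TWV_j\) are independent copies of \(X\), and
\[
\begin{gathered}
\det(1-J_NW)=\det(1-e^{-w/K}X^{(j)}),\\
(1-J_NW)^{-1}J_N=N^{-1/2}V_j(e^{w/K}-X^{(j)})^{-1}V_j^T .
\end{gathered}
\]
By Lemma~\ref{lem:wegner} and~\eqref{eq:couple}, in the reference model \(\norm{R_L}_2^2\lesssim K^{1+16\xi}\) on \(\cW\), with probability \(1-\cO(N^{-\xi})\). Moreover \(\Tr R_L=0\) because \(V_j^TV_j=0\), so \(\abs{\Tr\wh R}\le\sqrt L\) by~\eqref{eq:dual} and~\eqref{eq:couple}. For small \(\xi\), the cutoff therefore equals one with probability \(1-\cO(n^{-c})\).

Now~\eqref{eq:compare} with \(\varphi=1\) shows that the cutoff has expectation \(1-\cO(n^{-c})\) also for \((Q,\fc)\). On its support, and on the event~\eqref{eq:couple}, we have \(\norm{R_L}_2\le K\) on \(\cW\). Replacing \(W_L\) by \(W-\fc\) then multiplies \(\det(1-QW_L)\) by \(1+\cO(n^{-1})\) on \(\cW\). The same holds in the reference model. The first claim follows from~\eqref{eq:dp} and~\eqref{eq:compare}. Finally, on this event
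\[
\det\bigl(1-Q(\zeta)(W-\fc)\bigr)=\det\bigl(1-Q(w)(W-\fc)\bigr)\,(1-\lambda y^TTy)
\]
does not vanish for any \(\abs\lambda\le K^{-2}\). This is the second claim.\qed

\subsection{Proof of Proposition~\ref{prop:main}}
We condition on \(\cF_{s_*}\) and assume \(\mathcal E\). With an independent GOE matrix \(W\), we interpolate by
\[
H^{(s)}:=H_{s_*+s}+u^2(t-s)-u\sqrt{(t-s)/n}\,W,\qquad R:=(H^{(s)})^{-1},\qquad0\le s\le t .
\]
In this subsection scalars are regarded as functions of \(w\in\Gamma\), and \(\abs{\cdot}\) is the norm of the Sobolev space \(H^1(\Gamma)\). This is a Hilbert norm that dominates the supremum norm and satisfies \(\abs{fg}\lesssim\abs f\abs g\). For symmetric matrices we define the norm
\[
\norm A_*^4:=\sum_{ij}\abs{A_{ij}}^4+n\sum_i\abs{(A\be)_i}^4+\Bigl(\sum_i\abs{A_{ii}}^2\Bigr)^2 .
\]
We use the observable
\[
F:=\varphi\bigl(\fp[\det H^{(s)}]\bigr)\,\chi\Bigl(\frac{\norm{R-1}_*^4}{nK^{16}}\Bigr),
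\]
which is set to zero if \(H^{(s)}\) is singular somewhere on \(\Gamma\). Since \(\norm\cdot_*^4\) is a quartic form, \(F\) has bounded derivatives up to order three as a function of \(V:=(\fp,n^{-1/4}R)\), where the second component is measured in \(\norm\cdot_*\).

\subsubsection*{The Gaussian end}
With the notation of~\eqref{eq:Q} and Proposition~\ref{prop:gauss}, at \(s=0\) we have
\[
\det H^{(0)}=\det H_{s_*}\det(1-Q(W-\fc)),\qquad R=G+u\sqrt{t/n}\,GTG .
\]
We apply Proposition~\ref{prop:gauss} with the vectors \(y=c\sqrt{t/\Lambda}\,G(v+v')\), where \(v,v'\in\{e_1,\dots,e_n,\be\}\). By polarization, with probability \(1-\cO(n^{-c})\) all the functions \(v^T(R-G)v'\) are \(\cO(K^2n^{-1/4})\) within distance \(1/K\) of \(\Gamma\). Cauchy's estimate gives \(\norm{R-G}_*^4\lesssim nK^{12}\), and with~\eqref{eq:deloc} it gives \(\norm{G-1}_*^4\lesssim nK\). So the cutoff equals one on this event, and
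\begin{equation}\label{eq:start}
\E F|_{s=0}=a_N+\cO(n^{-c}).
\end{equation}

\subsubsection*{Comparison of the generators}
We have \(\frac{\mathrm d}{\mathrm ds}\E F=\E[\frac n2\Av\delta F-\cL F]\). Here \(\cL\) is the generator of \(\mathrm dH=u^2\mathrm ds-un^{-1/2}\mathrm dW_s\), where \(W_s\) is the GOE Brownian motion. We claim the pointwise inequality
\begin{equation}\label{eq:onesided}
\frac n2\Av\delta F-\cL F\ge-K^Cn^{1/4}.
\end{equation}
Outside of the support of \(F\) this is clear, because there \(\cL F=0\) and \(\delta F\ge0\).

On the support we use~\eqref{eq:update} and its notation with \(R\) in place of \(G\), and we suppress powers of \(K\). Let \(\kappa_a^4:=\sum_i\abs{R_{ia}}^4+n\abs{(R\be)_a}^4\). Then
\begin{equation}\label{eq:kappa}
\begin{gathered}
\norm{x_ax_b^T+x_bx_a^T}_*\lesssim\kappa_a\kappa_b,\qquad \Av\kappa_a^4\lesssim1,\qquad\Av\abs{\gamma_a}^2\lesssim n^{-1/2},\\
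\Av\abs{R_{ab}}^4\lesssim n^{-1},\qquad \Av_b\abs{R_{ab}}^2\le n^{-1/2}\kappa_a^2 .
\end{gathered}
\end{equation}
So for a small constant \(c\), all but a fraction \(\cO(1/n)\) of the pairs satisfy \(\abs{R_{ab}}+\abs{\gamma_a}\abs{\gamma_b}\le c\). For these pairs~\eqref{eq:Texp} holds in \(H^1(\Gamma)\), and \(\delta\fp\) is given by~\eqref{eq:dp} with \(v=\log\fd\). We write \(\delta V=V_1+V_2+V_3\), where \(V_1\) and \(V_2\) come from the following terms of \(\delta R\) and of \(\log\fd\):
\[
\begin{array}{lll}
V_1:& u(x_ax_b^T+x_bx_a^T), & -2uR_{ab},\\[2pt]
V_2:& u^2\bigl[R_{ab}(x_ax_b^T+x_bx_a^T)+\gamma_bx_ax_a^T+\gamma_ax_bx_b^T\bigr],\quad & -u^2(R_{ab}^2+\gamma_a\gamma_b).
\end{array}
\]
By~\eqref{eq:Texp},~\eqref{eq:kappa} and H\"older's inequality,
\[
\Av\norm{V_1}^4\lesssim n^{-1},\qquad\Av\norm{V_2}^2\lesssim n^{-1},\qquad\Av\norm{V_3}\lesssim n^{-3/4},
\]
where we set \(V_3=0\) for the excluded pairs. The excluded pairs contribute \(\cO(1/n)\) to the averages of \(\delta F\), \(\norm{V_1}\), \(\norm{V_1}^2\) and \(\norm{V_2}\). Taylor's formula gives
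\[
\Av\delta F=F'[\Av V_1]+\Av\Bigl(F'[V_2]+\frac12F''[V_1,V_1]\Bigr)+\cO(n^{-3/4}).
\]
We have \(\Av x_ax_b^T=n^{-1}R\be\be^TR\) and \(\Av R_{ab}=n^{-1}\be^TR\be\). Since \(\sum_i\abs{(R\be)_i}^4\lesssim1\), and hence \(\abs{\be^TR\be}\lesssim n^{1/4}\), we get \(\norm{\Av V_1}\lesssim n^{-3/4}\).

The second term equals \(\frac2n\cL F\) exactly. Indeed, the covariance of \(n^{-1/2}W\) is \(\frac n2\) times the second moment of \(e_ae_b^T+e_be_a^T\), which accounts for \(F''\). By It\^o's formula, the drifts of \(R\) and of \(\log\det H\) are
\[
u^2\Bigl(\braket{R-1}R^2+\frac{R^3}n\Bigr)\qquad\text{and}\qquad-\frac{u^2}{2n}\Bigl(\Tr R^2+(\Tr(R-1))^2\Bigr)+\frac{nu^2}2 .
\]
The term \(nu^2/2\) is holomorphic on \(\cD\) and does not contribute to~\eqref{eq:dp}. The remaining terms give \(\frac n2\Av V_2\). This proves~\eqref{eq:onesided}.

We integrate~\eqref{eq:onesided} over \([0,t]\) and use~\eqref{eq:start}. For small \(\epsilon\),
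\[
\E\varphi(\fp[\det H_d])\ge\E F|_{s=t}\ge a_N-\cO(n^{-c}+K^Cn^{-1/4})=a_N-\cO(n^{-c}).
\]
The same inequality for \(1-\varphi\) is the matching upper bound.\qed

\section{Local law outside of the spectrum}\label{sec:law}

In this section we prove Proposition~\ref{prop:law}. Let \(\cU\) be the union of the \(2q\) discs of radius \(\Lambda n^{-1/2}\) around the points \(d^{-1/2}e^{\pm\ii\theta_j}\). Two points of \(\cU\) are \emph{paired} if they lie in conjugate discs. For \(u_i\in\cU\) and \(0\le s\le s_*\) we write
\[
G_i:=G_s(u_i),\qquad m_{ij}:=\frac1{1-su_iu_j},\qquad\fm:=\frac d{d-s},\qquad h:=\frac{\fm}{\sqrt n}\lesssim\frac1K .
\]
We have \(m_{ij}=\fm(1+\cO(\Lambda h))\) for paired points and \(\abs{m_{ij}}\sim1\) otherwise. We also have \(\abs{1-su}\sim1\) on \(\cU\). These facts use that the angles are distinct and lie in \((0,\pi)\). We will often use that \(\int_0^s\fm\lesssim\log n\), and that \(\int_0^s\fm^{1+x}\lesssim\fm^x\) for \(x>0\).

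Let \(\cA f:=\partial_sf+\frac n2\Av\delta f\) be the drift of an observable \(f\). We use two standard tools.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If \(V\ge0\) and \(\cA V\le\alpha V+\beta\), where \(\alpha,\beta\ge0\) and \(\int\alpha=o(\log n)\), then \(e^{-\int\alpha}V-\int\beta\) is a supermartingale. Suppose that for all large even \(p\) there is such a \(V\ge\abs f^p\) with \(V_0+\int\beta\lesssim n^Cx^p\), where \(C\) does not depend on \(p\). Then \(\sup_s\abs f\prec x\).
\item\label{T2} A martingale with jumps at most \(x\) and predictable quadratic variation at most \(x^2\) is \(\cO_\prec(x)\), uniformly in time. This is Freedman's inequality~\cite{Fre}. We apply it separately on the dyadic ranges of \(\fm\).
\end{enumerate}
Once a bound of the form \(f\prec x\) has been proved, we may stop the process when \(\abs f>n^\xi x\). So we may use such a bound in later drift computations.

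\subsection{The local structure of the graph}
Let \(\ell:=\lfloor\frac1{100}\log_dn\rfloor\) and \(\psi:=d^{-\ell/2}\sim n^{-1/200}\). We choose \(\epsilon\) so small that \(\psi\le K^{-2}\). A vertex is \emph{exceptional} if its ball of radius \(3\ell\) contains a cycle. There is a deterministic sequence \(1\le\omega_n=o(\log n)\) such that with probability \(1-\cO(n^{-c})\) the following holds for all \(s\le d\).
\begin{enumerate}[label=(G)]
\item\label{G} Every ball of radius \(\ell\) contains at most one cycle. There are at most \(n^{1/10}\) exceptional vertices. For all \(k\), every ball of radius \(k\) has at most \(\omega_nd^k\) vertices.
\end{enumerate}
By monotonicity it suffices to check this at \(s=d\). A first moment count shows that the first property fails with probability \(\cO(\ell^Cd^{4\ell}/n)\), and that the expected number of exceptional vertices is \(\cO(\ell^2d^{6\ell})\). Balls are dominated by a Galton--Watson tree with Poisson\((d)\) offspring, and the supremum of its normalized generation sizes has all exponential moments. This gives the third property.

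Let \(\Phi_{ij}:=d^{-\dist(i,j)}\mathbf 1(\dist(i,j)\le\ell)\) and \(\vartheta_a:=\sum_i\Phi_{ia}^2\). Under~\ref{G} we have \(\vartheta_a\lesssim\omega_n\) and \(\norm\Phi\lesssim\ell\omega_n\). A new edge increases \(\sum_i\vartheta_i\) by at most \(2d^{-2}\vartheta_a\vartheta_b\). If \(\dist(a,b)>2\ell\), this is an equality up to \(\cO(\psi)\). Hence \(\cA\Av\vartheta_a=d^{-2}(\Av\vartheta_a)^2+\cO(\psi)\). By~\ref{T2} and Gronwall's inequality, as long as~\ref{G} holds,
\begin{equation}\label{eq:theta}
\Av\vartheta_a=(1-s/d^2)^{-1}+\cO_\prec(\psi),\qquad s\le d .
\end{equation}

Let \(\check G_{ij}\) be the sum of \(u^{\text{length}}\) over the non-backtracking walks from \(i\) to \(j\) of length at most \(\ell\). In a graph with at most one cycle, there are \(\cO(1)\) such walks with given endpoints and length. So \(\abs{\check G_{ij}}^2\lesssim\Phi_{ij}\).

We call a pair \((a,b)\) \emph{forbidden} if both vertices are exceptional. The probability that a forbidden pair arrives while~\ref{G} holds is \(\cO(n^{-4/5})\). For any other pair, the balls of radius \(\ell\) around \(a\) and \(b\), together with the new edge, contain at most one cycle. Decompose the walks in this subgraph at their passages through the new edge. With \(\check g\) the \(2\times2\) block of \(\check G\), we find that
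\begin{equation}\label{eq:local}
\check\cT:=\sum_{k\ge0}u\sigma\bigl((\check g-1)u\sigma\bigr)^k=\Bigl(\frac\sigma u+1-\check g\Bigr)^{-1}=\cO(1),\qquad \delta\check G=\check G\check\cT\check G+\cO(\psi).
\end{equation}
The series converges absolutely. In the second formula \(\check\cT\) acts on the coordinates \(a,b\), and the error is entrywise. It comes from the walks of length larger than \(\ell\). For fixed \(i,j\), the increment \(\delta\check G_{ij}\) vanishes unless one endpoint of the new edge is within distance \(\ell\) of \(i\), and the other one is exceptional or within distance \(2\ell\) of \(\{i,j\}\). This leaves \(\cO(n^{1/5})\) pairs.

\subsection{A priori bounds}\label{sec:apriori}
We treat \(\be\) as an additional index. Thus \(\alpha,\beta\) range over the vectors \(e_1,\dots,e_n,\be\), and \(G_{\alpha\beta}:=\alpha^TG\beta\), \(x_\alpha:=G\alpha\). We put \(\check G_{i\be}:=0\), \(\check G_{\be\be}:=(1-su)^{-1}\), and \(Z_{\alpha\beta}:=G_{\alpha\beta}-\check G_{\alpha\beta}\).

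Let \(\tau\) be the first time at which~\ref{G} fails, or a forbidden pair arrives, or one of the bounds
\begin{equation}\label{eq:stop}
\begin{gathered}
\abs{Z_{\alpha\beta}}\le\Lambda\psi,\qquad\norm{x_\alpha}^2\le\Lambda\fm,\qquad\norm G\le\Lambda\fm^{3/2},\qquad\norm\gamma^2\le\Lambda\fm,\\
\abs{\Tr(G-1)}\le\Lambda\fm^{3/2},\qquad\abs{\braket{G_1G_2}-m_{12}}\le K^{-1/2}\fm,\qquad\braket{\abs G^4}\le\fm^4\log n
\end{gathered}
\end{equation}
fails for some spectral parameters in \(\cU\). All processes are stopped at \(\tau\wedge s_*\), and all drifts are computed before this time. We will improve each bound in~\eqref{eq:stop}.

For pairs that are not forbidden,~\eqref{eq:local} and~\eqref{eq:stop} imply \(\cT=\cO(1)\), so~\eqref{eq:Texp} holds. A forbidden pair stops the process, so we are free to redefine its effect. We let it change \(G\) by~\eqref{eq:update} with \(\cT:=u\sigma+u^2\sigma(g-1)\sigma\), and we let it leave \(Z\) unchanged. Then~\eqref{eq:Texp} holds for all pairs.

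Let \(\varrho:=\omega_n+\fm(\log n)^{-2}\). Since \(\int\varrho=o(\log n)\), any rate \(\cO(\varrho)\) is allowed in~\ref{T1}. Before time \(\tau\),
\begin{equation}\label{eq:basic}
\abs{G_{\alpha\beta}}\lesssim1,\qquad\sum_\beta\abs{G_{\alpha\beta}}^4\lesssim\varrho,\qquad \Av_b\bigl(\abs{\cT_{12}-u}^2+\abs{\cT_{11}}^2\bigr)\lesssim\frac{\Lambda\fm}n .
\end{equation}
The last bound holds for every fixed \(a\). We split \(\delta G=\delta_0+\delta_1\), where \(\delta_0:=u(x_ax_b^T+x_bx_a^T)\). Averaging~\eqref{eq:update} gives
\begin{equation}\label{eq:drift}
\cA G=ux_\be x_\be^T+G(\Omega+\Omega')G,\qquad\norm\Omega_2\lesssim\Lambda\sqrt{\fm/n},\qquad\norm{\Omega'}\lesssim\Lambda\fm^{3/2}/n .
\end{equation}
Here \(\Omega_{ab}=(\cT_{12}-u)/n\), and \(\Omega'\) is diagonal with
\begin{equation}\label{eq:Omega}
\Omega'_{aa}=\Av_b\cT_{11}=u^2\braket{G-1}+\cO\bigl((\norm{x_a}^2+\norm\gamma^2)/n\bigr).
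\end{equation}
In particular \(\norm{\Omega+\Omega'}\norm G\lesssim\Lambda^2h\fm\lesssim\varrho\).

\begin{lemma}\label{lem:apriori}
Up to and including time \(\tau\wedge s_*\), for each \(u\in\cU\),
\[
\abs{Z_{\alpha\beta}}\prec\psi,\quad\norm{x_\alpha}^2\prec\fm,\quad\norm G\prec\fm^{3/2},\quad\norm\gamma^2\prec\fm,\quad\abs{\Tr(G-1)}\prec\fm^{3/2}.
\]
\end{lemma}

\begin{proof}
Let \(p\) be a large even integer.

\emph{Step 1: Entries.} Let \(V:=\sum_{\alpha\beta}\abs{Z_{\alpha\beta}}^p\). By Taylor's formula,
\[
\cA V\lesssim\sum_{\alpha\beta}\Bigl(\abs{Z_{\alpha\beta}}^{p-1}\abs{\cA Z_{\alpha\beta}}+\abs{Z_{\alpha\beta}}^{p-2}n\Av\abs{\delta Z_{\alpha\beta}}^2+n\Av\abs{\delta Z_{\alpha\beta}}^p\Bigr).
\]
For each of the three types of index pairs, \(uG_{\alpha\be}G_{\be\beta}-\partial_s\check G_{\alpha\beta}=\cO(\abs{Z_{\alpha\beta}}+\psi)\). The jumps of \(\check G_{\alpha\beta}\) and the forbidden pairs have total rate \(\cO(n^{-4/5})\). So~\eqref{eq:basic} and~\eqref{eq:drift} give
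\[
\abs{\cA Z_{\alpha\beta}}\lesssim\abs{Z_{\alpha\beta}}+\fm\psi,\qquad n\Av\abs{\delta Z_{\alpha\beta}}^2\lesssim\frac{\Lambda^2\fm^2}n+n^{-4/5}\lesssim\fm\psi^2 .
\]
For the last term we use~\eqref{eq:local} and \(\cT-\check\cT=\cT(g-\check g)\check\cT\). They give
\[
\delta Z=G\cT Z+Z\check\cT\check G+G\cT Z\check\cT\check G+\cO(\psi).
\]
For large \(p\) we have \(\sum_\alpha\abs{(G\cT)_{\alpha a}}^p\lesssim\vartheta_b+\vartheta_a\abs{\gamma_b}^p\). This is \(\cO(\omega_n)\), and by~\eqref{eq:theta} its average over \(b\) is \(\cO(1)\). The same holds for \(\check G\check\cT\), and with \(a\) and \(b\) exchanged. Hence
\[
n\Av\sum_{\alpha\beta}\abs{\delta Z_{\alpha\beta}}^p\lesssim\omega_nV+n^3\psi^p .
\]
By Young's inequality \(\cA V\lesssim\varrho V+n^3\fm(\psi\log^2n)^p\), and~\ref{T1} applies.

\emph{Step 2: Rows.} Let \(y_\alpha:=\norm{x_\alpha}^2/\fm\) and \(V:=\sum_\alpha y_\alpha^p\). We have
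\begin{equation}\label{eq:rows}
\begin{gathered}
\frac n2\Av\norm{\delta_0\alpha}^2=\Bigl(\abs u^2\braket{\abs G^2}+\cO\Bigl(\frac{\norm G^2}n\Bigr)\Bigr)\norm{x_\alpha}^2,\\
n\Av\norm{\delta_1\alpha}^2\lesssim\frac{\Lambda^2\fm^2}n\norm{x_\alpha}^2 .
\end{gathered}
\end{equation}
Since \(\abs u^2\braket{\abs G^2}=\fm/d+\cO(\varrho)\) and \(\partial_s\fm=\fm^2/d\), the main terms in \(\cA y_\alpha\) cancel. With~\eqref{eq:drift} we get \(\abs{\cA y_\alpha}\lesssim\varrho y_\alpha+\abs{G_{\be\alpha}}\sqrt{y_\alpha y_\be}\). By H\"older's inequality this contributes \(\cO(\varrho V)\) to \(\cA V\).

Put \(C_{\alpha b}:=x_\alpha^*x_b/\fm\). Then \(\abs{C_{\alpha b}}^2\le y_\alpha y_b\), and the row and column sums of \(\abs{C_{\alpha b}}^2\) are \(\cO(\Lambda^3\fm^2)\). Up to exchanging \(a\) and \(b\), the jump \(\abs{\delta y_\alpha}\) is bounded by a sum of the terms
\begin{equation}\label{eq:three}
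\abs{G_{\alpha a}}^2y_b,\qquad\abs{G_{\alpha a}}\abs{C_{\alpha b}},\qquad\abs{G_{\alpha a}}\abs{\gamma_b}(y_\alpha+y_a).
\end{equation}
For each of these terms \(I_\alpha\) we need to bound \(n\Av\sum_\alpha(y_\alpha^{p-2}I_\alpha^2+I_\alpha^p)\). For the first one we get \(\cO(\varrho V)\), by~\eqref{eq:basic} and \(\sum_\alpha y_\alpha^{p-2}\Av y_b^2\lesssim V\). For the second one we get \(\cO(\Lambda^4h^2\fm\sum_\alpha y_\alpha^{p-2})\). For the third one we get \(\cO(\Lambda^2h^2V)\). So \(\cA V\lesssim\varrho(V+n)\), and~\ref{T1} applies.

\emph{Step 3: Operator norm.} Let \(T_k:=\braket{\abs G^k}\) and \(f:=\Tr(G\overline G)^{p/2}=nT_p\). Let \(f_j\) be the part of \(\delta f\) of degree \(j\) in \(\delta G\). By~\eqref{eq:drift} and Step 2,
\[
n\abs{\Av f_1}\lesssim n^\xi\fm\,nT_{p-1}+\Lambda^2h\fm f .
\]
A term of \(f_j\) is a product of \(j\) entries of \(\cT\) or \(\overline\cT\) and of \(j\) entries, with indices in \(\{a,b\}\), of alternating words in \(G,\overline G\). The lengths \(k_i\ge2\) of these words sum to \(p+j\). Write \(G=U\diag(\varsigma_i)U^T\) and \(\nu_a:=\sum_i\varsigma_i^2\abs{U_{ai}}^2\delta_{\varsigma_i}\). This measure has mass \(\norm{x_a}^2\), and \(\Av\int x^{k-2}\dd\nu_a=T_k\). Each of the entries of a word of length \(k\) is bounded by \(\int x^{k-2}\dd(\nu_a+\nu_b)\). By H\"older's inequality their product is at most
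\begin{equation}\label{eq:cheb}
(\norm{x_a}^2+\norm{x_b}^2)^{j-1}\int x^{p-j}\dd(\nu_a+\nu_b).
\end{equation}
Hence \(\Av\abs{f_j}\lesssim(n^\xi\fm)^{j-1}T_{p+2-j}\). We use this for \(j\ge3\).

Since \(f\) is convex, \(f_2\) is a non-negative quadratic form, so \(f_2(\delta G)\le\frac54f_2(\delta_0)+5f_2(\delta_1)\). Apply~\eqref{eq:cheb} separately to the three summands of \(\delta_1\), noting that \(\cT_{11}x_ax_a^T\) involves only \(\nu_a\). With~\eqref{eq:basic} this gives \(n\Av f_2(\delta_1)\lesssim\Lambda^2h^2f\).

In \(f_2(\delta_0)\), the entries of the two words are both diagonal or both off-diagonal. Diagonal entries average to products of normalized traces. The \(p\) choices of adjacent insertions give \(2\abs u^2T_2T_p\) each. The other choices give \(\cO(T_3T_{p-1})\), by the log-convexity of \(T_k\). Off-diagonal entries give \(\cO(n^{-1}\sqrt{T_4T_{2p}})=\cO(n^{-1/2}T_4^{1/2}T_p)\). We have \(T_3\le\sqrt{T_2T_4}\lesssim\fm^{5/2}\log n\), and therefore
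\[
\frac n2\Av f_2(\delta_0)\le(p+o(1))\frac{\fm}df+n^\xi\fm^{5/2}\,nT_{p-1}.
\]
We absorb all terms with \(T_k\), \(k<p\), by Young's inequality and obtain
\[
\cA f\le\frac{3p}2\frac{\fm}df+Cn^{1+C\xi p}\fm^{1+3p/2}.
\]
So \(\cA(f/\fm^{3p/2})\lesssim n^{1+C\xi p}\fm\), and~\ref{T1} applies.

\emph{Step 4: Diagonal.} The Gram matrix of the matrices \(x_ix_i^T\) has norm at most \(\max_i\sum_j\abs{x_i^*x_j}^2\prec\fm^4\). So by~\eqref{eq:drift} and Step 1,
\[
\norm{\cA\gamma}\prec\norm{x_\be}_4^2+\fm^2\norm\Omega_2+\sqrt n\,\fm\norm{\Omega'}\prec\fm^{3/2}.
\]
We have \(\abs{\delta\gamma_i}\lesssim\abs{G_{ia}G_{ib}}+\abs{\gamma_b}\abs{G_{ia}}^2+\abs{\gamma_a}\abs{G_{ib}}^2\). Hence \(\norm{\delta\gamma}^2\prec\fm\) and \(n\Av\norm{\delta\gamma}^2\lesssim n^\xi\fm^2+\varrho\norm\gamma^2\). For \(z:=\norm\gamma/\sqrt{\fm}\) this gives
\[
\cA z^p\lesssim n^\xi\fm z^{p-1}+(z^{p-2}+n^{\xi p})(n^\xi\fm+\varrho z^2)\lesssim\varrho\,(z^p+n^{C\xi p}),
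\]
and~\ref{T1} applies. From now on the factors \(\Lambda\) in~\eqref{eq:basic},~\eqref{eq:drift} and~\eqref{eq:rows} can be replaced by \(\cO_\prec(1)\).

\emph{Step 5: Trace.} We have \(\norm{G^2}_2\prec\sqrt n\,\fm^2\). By~\eqref{eq:drift} and~\eqref{eq:Omega},
\[
\cA\Tr(G-1)=u^2\braket{G^2}\Tr(G-1)+\cO_\prec(\fm^{5/2}).
\]
Here \(\abs{\braket{G^2}}\lesssim\varrho\), because \(u\) is not paired with itself. Moreover \(\abs{\delta\Tr G}\prec\fm\) and \(n\Av\abs{\delta\Tr G}^2\prec\fm^4\). The claim follows from~\ref{T2} and Gronwall's inequality.
\end{proof}

\subsection{Traces of products}
The diagonal entries of \(G_1G_2\) do not concentrate. Their fluctuations shift the edge, and they also determine the density there. We describe them as follows.

A process \(y\) in \(\CC^n\) with \(y_i(0)=1\) is called a \emph{weight} if
\begin{equation}\label{eq:weight}
\begin{gathered}
\abs{y_i}+\abs{\delta y_i}\prec1,\qquad\abs{\cA y_i}\prec\fm/K,\qquad\norm{\delta y}_1\prec\fm^{3/2},\\
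\Av\norm[\big]{\delta y-d^{-1}(y_b\Phi e_a+y_a\Phi e_b)}^2\prec\fm/K^2 .
\end{gathered}
\end{equation}
For any process \(y\), let \(\Delta_s[y]\) be the martingale obtained by compensating the sum of the jumps \(2y_ay_b/n\). If \(y_i\prec1\), then \(\Delta_s[y]\prec n^{-1/2}\) by~\ref{T2}.

\begin{lemma}\label{lem:weight}
Any two weights \(y,y'\) satisfy
\[
\Av y_ay'_a=(1-s/d^2)^{-1}+\cO_\prec(1/K),\qquad\Delta_s[y]-\Delta_s[y']\prec(nK)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let \(f:=n^{-1}y^Ty'\). Since \(\norm{\Phi e_a}^2=\vartheta_a\) and \(\norm\Phi\prec1\), the bounds~\eqref{eq:weight} give
\[
\cA f=\tfrac12\Av\delta y^T\delta y'+\cO_\prec(\fm/K)=d^{-2}(\Av\vartheta_a)f+\cO_\prec(\fm/K).
\]
The jumps of \(f\) are \(\cO_\prec(\fm^{3/2}/n)\), so its martingale part is \(\cO_\prec(h)\). The first claim follows from~\eqref{eq:theta} and Gronwall's inequality. The conjugate of a weight is a weight. So the first claim implies \(\Av\abs{y_a-y_a'}^2\prec1/K\), and the second one follows from~\ref{T2}.
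\end{proof}

\begin{lemma}\label{lem:traces}
Up to and including time \(\tau\wedge s_*\), the following holds.
\begin{enumerate}[label=(\roman*)]
\item If \(u_1,u_2\) are not paired, then \(\braket{G_1G_2}=m_{12}+\cO_\prec(h^2\fm+h\sqrt{\fm})\).
\item If \(u_1,u_2\) are paired, then \(y_i:=(G_1G_2)_{ii}/m_{12}\) is a weight, and
\[
\frac1{u_1u_2\braket{G_1G_2}}=\frac1{u_1u_2}-s-\Delta_s[y]+\cO_\prec\Bigl(\frac1{K\sqrt n}\Bigr).
\]
\item \(\braket{G_1G_2G_3}=m_{12}m_{23}m_{31}+\cO_\prec(h\fm^{5/2})\).
\item If all cyclically adjacent points among \(u_1,\dots,u_4\) are paired, then
\[
\frac{\braket{G_1G_2G_3G_4}}{m_{12}m_{23}m_{34}m_{41}}=m_{13}+m_{24}+\frac1{1-s/d^2}-2+\cO_\prec(1/K).
\]
Otherwise \(\braket{G_1G_2G_3G_4}\prec\fm^3+h\fm^4\).
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}, any product \(P\) of \(k\ge2\) matrices \(G_i\) satisfies
\begin{equation}\label{eq:power}
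\max_{ab}\abs{P_{ab}}\prec\fm^{3k/2-2},\qquad(\Av\abs{P_{ab}}^2)^{1/2}\prec h\,\fm^{3k/2-2}.
\end{equation}
We also have \(\Av\norm{\cT-u\sigma}^2\prec h^2/\fm\). Call off-diagonal entries \(P_{ab}\) and entries of \(\cT-u\sigma\) \emph{small}. By the Cauchy--Schwarz inequality, one small factor in an average gains \(h\), and two small factors gain \(h^2\).

Let \(S_{1\dots k}:=\braket{G_1\cdots G_k}\), with indices read cyclically. The terms of \(n\,\delta S_{1\dots k}\) with \(j\) insertions of \(\delta G\) are traces of \(2\times2\) matrices, in which \(j\) matrices \(\cT\) alternate with the \(\{a,b\}\)-blocks of \(j\) products \(P\). By~\eqref{eq:power} they are \(\cO_\prec(\fm^{(3k-j)/2})\). A term without small factors requires \(j\) to be even. Hence
\begin{equation}\label{eq:mart}
\abs{\delta S_{1\dots k}}\prec\frac{\fm^{(3k-1)/2}}n,\qquad n\Av\abs{\delta S_{1\dots k}}^2\prec\Bigl(h^4+\frac{h^2}{\fm}\Bigr)\fm^{3k-3}.
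\end{equation}

By~\eqref{eq:drift} and~\eqref{eq:power}, the terms with \(j=1\) contribute \(\cO_\prec(h^2\fm^{3k/2-1})\) to the drift. The terms with \(j\ge2\) and a small factor contribute \(\cO_\prec(h\fm^{3k/2-1})\). For \(k=2\) we need one more factor \(h\). In this case the only terms with exactly one small factor are multiples of \((\cT_{12}-u)P_{aa}P_{bb}\). By~\eqref{eq:Texp} their average is \(\cO_\prec(\fm^2\norm G/n+\fm^3/n)=\cO_\prec(h^2\fm^2)\). Collecting the terms without small factors, we obtain
\begin{align}
\cA S_{12}&=u_1u_2S_{12}^2+\cO_\prec(h^2\fm^2),\label{eq:S2}\\
\cA S_{123}&=\sum_iu_iu_{i+1}S_{i,i+1}\,S_{123}+\cO_\prec(h\fm^{7/2}),\label{eq:S3}\\
\cA S_{1234}&=\sum_iu_iu_{i+1}S_{i,i+1}\,S_{1234}+u_1u_3S_{123}S_{341}+u_2u_4S_{234}S_{412}\label{eq:S4}\\
&\quad+u_1u_2u_3u_4\Av(G_1G_2)_{aa}(G_3G_4)_{aa}(G_2G_3)_{bb}(G_4G_1)_{bb}+\cO_\prec(h\fm^5).\notag
\end{align}

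If \(u_1,u_2\) are not paired, then \(\abs{S_{12}}\lesssim\varrho\). Since \(\partial_sm_{12}=u_1u_2m_{12}^2\), part (i) follows from~\eqref{eq:mart},~\eqref{eq:S2},~\ref{T2} and Gronwall's inequality.

If \(u_1,u_2\) are paired, then \(\abs{S_{12}}\sim\fm\), and~\eqref{eq:mart} and~\eqref{eq:S2} give \(\cA(1/S_{12})=-u_1u_2+\cO_\prec(h^2)\). The error integrates to \(\cO_\prec(h/\sqrt n)\). By~\eqref{eq:mart} the martingale part of \(1/S_{12}\) is \(\cO_\prec(n^{-1/2})\). Together with (i), we get in all cases
\begin{equation}\label{eq:S2crude}
S_{12}=m_{12}+\cO_\prec(h\fm).
\end{equation}
In the paired case, the term of \(\delta S_{12}\) without small factors is \(2u_1u_2m_{12}^2y_ay_b/n\). So \(\delta(1/S_{12})\) differs from \(-2u_1u_2y_ay_b/n\) by a quantity that is \(\cO_\prec(\sqrt{\fm}/n)\) for all pairs, and \(\cO_\prec(h\sqrt{\fm}/n)\) in mean square. By~\ref{T2} this proves the formula in (ii).

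We check that \(y\) is a weight. The first and third bounds in~\eqref{eq:weight} follow from~\eqref{eq:update} and Lemma~\ref{lem:apriori}. The computation~\eqref{eq:rows}, for two spectral parameters, together with~\eqref{eq:drift}, gives
\[
\cA(G_1G_2)_{ii}=u_1u_2S_{12}(G_1G_2)_{ii}+\cO_\prec(h\fm^2+\psi\fm).
\]
With~\eqref{eq:S2crude} this is the second bound. Finally, \(\delta y_i\) is the sum of
\[
u_1u_2\bigl[(G_1)_{ia}(G_2)_{ia}y_b+(G_1)_{ib}(G_2)_{ib}y_a\bigr]
\]
and of terms with an additional factor. The latter are of the last two types in~\eqref{eq:three}, or they are bounded by an entry \(G_{ia}\) or \(G_{ib}\) times \(\norm{\cT-u\sigma}+\abs{P_{ab}}/\fm\), with \(P\) of length two. The average of their squares, summed over \(i\), is \(\cO_\prec(h^2\fm)\). If \(a\) is not exceptional, then \(\check G_{ia}=u^{\dist(i,a)}\mathbf 1(\dist(i,a)\le\ell)\), and so \(\sum_i\abs{(G_1)_{ia}(G_2)_{ia}-\Phi_{ia}}^2\prec\psi^2\fm\). Exceptional vertices have density at most \(n^{-9/10}\). This proves the last bound in~\eqref{eq:weight}, and hence (ii).

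For \(k=3,4\) we divide \(S_{1\dots k}\) by \(\prod_im_{i,i+1}\). This product has size \(\fm^\nu\), where \(\nu\) is the number of paired neighbors. By~\eqref{eq:S2crude}, the division reduces the coefficient of the linear term in~\eqref{eq:S3} and~\eqref{eq:S4} to \(\cO_\prec(h\fm)\). We have \(\nu\le3k/2-2\). So the drift errors and the martingale part of the quotient are \(\cO_\prec(h\fm^{3k/2-2-\nu})\). This proves (iii).

If not all neighbors are paired in (iv), then \(\nu\le2\). The remaining terms in~\eqref{eq:S4} are \(\cO_\prec(\fm^4+h\fm^5)\), and the claim follows. If all neighbors are paired, then by (iii) and Lemma~\ref{lem:weight} the drift of the quotient is
\[
u_1u_3m_{13}^2+u_2u_4m_{24}^2+d^{-2}(1-s/d^2)^{-2}+\cO_\prec(\fm/K).
\]
Its initial value is one, and integration proves (iv).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:law}}
Lemmata~\ref{lem:apriori} and~\ref{lem:traces} improve every bound in~\eqref{eq:stop}. They hold simultaneously on a polynomially fine grid of spectral parameters. If no forbidden pair has arrived, they extend to all of \(\cU\) by the resolvent identity. Hence \(\tau>s_*\) with probability \(1-\cO(n^{-c})\).

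Let \(y^\circ\) be the weight associated with \(u_1=\overline{u_2}=d^{-1/2}e^{\ii\theta_1}\). We define
\[
\Delta:=\Delta_{s_0}[y^\circ],\qquad s_0:=d-n^{-1/4}.
\]
Here we use the process without stopping, and we set \(\Delta:=0\) if this is undefined or exceeds \(1\) in modulus. So \(\Delta\) does not depend on \(N\). If \(y_i\prec1\), the increments of \(\Delta_s[y]\) after time \(s_0\) are \(\cO_\prec(n^{-5/8})\). By Lemma~\ref{lem:weight}, every weight satisfies
\begin{equation}\label{eq:Delta}
\Delta_s[y]=\Delta+\cO_\prec((nK)^{-1/2}),\qquad s\ge s_0 .
\end{equation}
On the event \(\tau>s_*\) we have \(\Delta\prec n^{-1/2}\). So \(u(w)\) lies in the discs concentric with those of \(\cU\) and of half the radius.

At time \(s_*\) we have \(\fm=d/t\) and \(h\sim1/K\). Lemma~\ref{lem:apriori} gives \(\abs{\Tr Q-\fc}+\norm Q\prec1/K\). By Lemma~\ref{lem:traces}, the traces with \(\mu_k=0\) are \(\cO_\prec(K^{-2})\) for \(k=2,3\) and \(\cO_\prec(K^{-3})\) for \(k=4\). For paired letters, Lemma~\ref{lem:traces}(ii),~\eqref{eq:par},~\eqref{eq:u} and~\eqref{eq:Delta} give
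\[
\Tr Q(w)\overline{Q(w')}=\frac t{t+t(w+\overline{w'})/K+\cO_\prec((nK)^{-1/2})}=e^{-(w+\overline{w'})/K}+\cO_\prec(K^{-3/2}).
\]
In Lemma~\ref{lem:traces}(iv) the dependence on the angle cancels, since
\[
m_{13}+m_{24}=\frac1{1-e^{2\ii\theta_j}}+\frac1{1-e^{-2\ii\theta_j}}+\cO(t)=1+\cO(t).
\]
So the right side there equals \(1/(d-1)+\cO_\prec(1/K)\), and
\[
\Tr Q_1Q_2Q_3Q_4=\frac{t^2\fm^4}{nd^2(d-1)}\bigl(1+\cO_\prec(\Lambda/K)\bigr)=K^{-2}\bigl(1+\cO_\prec(\Lambda/K)\bigr).
\]
This is the origin of the factor \(n(d-1)\) in~\eqref{eq:Pi}. We have shown that \((Q,\fc)\) is admissible. The bound on \(\norm{Gv}\) is part of~\eqref{eq:stop}.

It remains to prove~\eqref{eq:deloc}. Let \(V_\alpha:=\sum_j\abs{G_{\alpha j}}^4\). By~\eqref{eq:basic}, \eqref{eq:drift} and Lemma~\ref{lem:apriori},
\[
\begin{gathered}
\abs{\cA G_{\alpha j}}\lesssim\abs{G_{\be j}}+n^\xi h\sqrt{\fm},\qquad n\Av\abs{\delta G_{\alpha j}}^2\prec h^2,\\
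n\Av\sum_j\abs{\delta G_{\alpha j}}^4\lesssim\varrho V_\alpha,\qquad\sum_j\abs{G_{\alpha j}}^3\prec\sqrt{\fm V_\alpha}.
\end{gathered}
\]
Taylor's formula gives \(\cA V_\alpha\lesssim\varrho(V_\alpha+V_\be+1)\). So the stopped process satisfies \(\E V_\alpha\le n^{o(1)}\), uniformly in \(\alpha\) and \(u\). By Markov's inequality, the average over \(\cU\) of \(V_\be+n^{-1}\sum_iV_i\) is at most \(K\), with probability \(1-\cO(n^{-c})\). We also have \(\norm\gamma^2\le\Lambda\fm\le\sqrt n\) on \(\cU\). The mean value inequality, applied to each entry, gives~\eqref{eq:deloc}.\qed

\appendix
\section{The Perron eigenvalue}\label{app:perron}

\begin{proof}[Proof of Proposition~\ref{prop:perron}]
We run the flow of Section~\ref{sec:law} for \(G=G_s(v)\), up to time \(d\). Here \(v\) is a real number with \(\abs{v-1/d}\le\Lambda n^{-1/2}\), taken from a grid of spacing \(1/n\). Put
\[
r_i:=\sum_jG_{ij},\qquad\mu:=\Av r_a,\qquad y_i:=r_i/\mu .
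\]
We stop when~\ref{G} fails, or a forbidden pair arrives, or one of the bounds
\begin{equation}\label{eq:stopP}
\abs{Z_{ij}}\le\Lambda\psi,\quad y_i\le\Lambda,\quad\Tr(G-1)\le\Lambda\mu,\quad\int_0^s\mu\le\log^2n,\quad\mu\le K^{1/4}\sqrt n
\end{equation}
fails, where \(i,j\in[n]\). Forbidden pairs are treated as before. The series in~\eqref{eq:local} now has non-negative terms and a bounded sum, so it still converges when \(\check g\) is replaced by \(g\). By induction on the edges, \(G\) is the convergent sum over non-backtracking walks. In particular \(G_{ij}\), \(\gamma_i\) and their increments are non-negative.

Let now \(\varrho:=\omega_n+\mu(\log n)^{-2}\). We have \(G_{ij}\lesssim1\), \(\sum_jG_{ij}^2\lesssim\varrho\) and \(\Av_b(G_{ab}+\gamma_b)\lesssim\Lambda\mu/n\). Hence \(n\Av\delta G_{ij}\lesssim\Lambda^2\mu^2/n\le\mu\psi^2\). Step 1 of Lemma~\ref{lem:apriori} applies with \(\mu\) in place of \(\fm\) and without the index \(\be\). It gives \(Z_{ij}\prec\psi\).

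By~\eqref{eq:update} and~\eqref{eq:Texp} we have \(\cA r_i=v\mu r_i(1+\cO(\Lambda^2\mu/n))\) and \(\delta\mu\lesssim\Lambda^2\mu^2/n\). Therefore \(\abs{\cA y_i}\lesssim\Lambda^2\mu^2y_i/n\lesssim\varrho y_i\), and
\[
\abs{\delta y_i}\lesssim G_{ia}(y_b+\gamma_by_a)+G_{ib}(y_a+\gamma_ay_b)+y_i\Lambda^2\mu/n .
\]
These jumps are estimated like the first and third terms in~\eqref{eq:three}. We get \(\cA\sum_iy_i^p\lesssim\varrho\sum_iy_i^p\), and so \(y_i\prec1\).

Next, \(\delta\Tr G\prec\mu\) and \(\cA\Tr G\lesssim n^\xi\mu^2+\varrho\Tr(G-1)\). Since \(\mu\) is increasing,~\ref{T1} applies to \((\Tr(G-1)/\mu)^p\) and gives \(\Tr(G-1)\prec\mu\). We have improved the first three bounds in~\eqref{eq:stopP}.

From \(n\,\delta\mu=(r_a,r_b)\cT(r_a,r_b)^T\) we obtain
\[
\delta\frac1\mu=-\frac{2v}ny_ay_b+\cO_\prec\Bigl(\frac{G_{ab}+\gamma_a+\gamma_b+\mu/n}n\Bigr).
\]
By~\ref{T2} the errors sum to \(\cO_\prec(1/n)\). Since \(\Av y_a=1\),
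\begin{equation}\label{eq:mu}
\frac1{v\mu}=\frac1v-s-\Delta_s[y]+\cO_\prec(1/n).
\end{equation}
In particular \(\mu\sim\fm\) for \(s\le s_*\). Moreover,
\[
\delta y_i=v(G_{ia}y_b+G_{ib}y_a)+\cO_\prec\bigl((G_{ia}+G_{ib})(G_{ab}+\gamma_a+\gamma_b)+\mu/n\bigr),
\]
and \(\norm{Ge_a-\Phi e_a}^2\prec\psi\mu\) if \(a\) is not exceptional. So \(y\) is a weight on \([0,s_*]\). Since \(y_i\prec1\) also afterwards,~\eqref{eq:Delta} holds for \(y\) up to the stopping time.

Let \(\kappa:=n^{-1/2}K^{-1/5}\). If \(1/v\ge d+\Delta+\kappa\), then~\eqref{eq:Delta} and~\eqref{eq:mu} improve the last two bounds in~\eqref{eq:stopP} as well. So with probability \(1-\cO(n^{-c})\), for all such grid points the flow reaches time \(d\). At that time
\begin{equation}\label{eq:mufinal}
\mu(v)=\frac{d\,(1+o(1))}{1/v-d-\Delta}.
\end{equation}
Let \(v\) be the largest of these grid points. The generating function of the non-backtracking walks converges at \(v\), so \(\lambda_1\le1/v=d+\Delta+\cO(\kappa)\).

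For the lower bound, note that \(\mu\) is a power series with non-negative coefficients, and hence convex. Comparing~\eqref{eq:mufinal} at \(v\) and at a grid point at distance about \(\kappa\) gives \(\mu'(v)\gtrsim\kappa^{-2}\). Freeze the vector \(r=r(v)\) and let \(f(x):=n^{-1}r^TH_d(x)r\). Then
\[
f(v)=\mu(v)\sim\kappa^{-1},\qquad f'(v)=-\mu'(v),\qquad\abs{f''}\lesssim\omega_n\Lambda^2\kappa^{-2}\quad\text{near }v .
\]
So \(f(v+C\kappa)<0\) for a large constant \(C\). The matrix \(H_d(x)\) is real symmetric and \(H_d(0)=1\), so \(\det H_d\) has a zero in \((0,v+C\kappa)\). By the Ihara--Bass formula, \(\lambda_1\ge1/(v+C\kappa)=d+\Delta-\cO(\kappa)\).
\end{proof}

\end{document}
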